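\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Cp}{Cap}

\title[An arctic sphere for the three-dimensional dimer model]{The Kasteleyn transition and an arctic sphere\\ for the three-dimensional dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain explicit asymptotic formulas for the free energy and limit shapes of the standard dimer model on $\Z^d$, $d\ge3$, next to a frozen phase.

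We first compute the singularity of the free energy at the freezing transition. In three dimensions it is $\frac{25}{48\pi}g^2\log(1/g)$, where $g$ is the distance to the critical point. This proves, on $\Z^3$, the logarithmic law predicted by Bhattacharjee, Nagle, Huse and Fisher in 1983. The same formula holds for the multinomial dimer model at every finite multiplicity.

We then prove a variational principle, with an explicit rate function, for uniform dimer covers of a box of height $2n$ crossed by a dilute bundle of $m$ flux lines, and we find explicit minimizers in every dimension. In three dimensions, for $\log^3n\ll m\ll n^2$, the limit shape of a bundle with small ends fills an ellipsoid of equatorial radius $2\big(mn^2/(5\log(n/\sqrt m))\big)^{1/4}$.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{dimer cover} of a graph is a set of edges that touches each vertex exactly once. On planar lattices, much of the theory of random dimer covers consists of exact formulas. The free energy is an explicit integral \cite{KOS}, large regions have deterministic limit shapes \cite{CKP}, and the boundary of the frozen part can often be computed, the first example being the arctic circle \cite{JPS}. The general theory rests on determinants, which are not available on $\Z^d$ for $d\ge3$.

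Chandgotia, Sheffield and Wolfram \cite{CSW} proved a variational principle on $\Z^3$, but its surface tension is defined only abstractly. Kenyon and Wolfram \cite{KW} found explicit free energies and limit shapes in all dimensions by passing to the multinomial model of \cite{KP}, in which each vertex is covered $N$ times, and letting $N\to\infty$. That limit has no frozen phase and its limit shapes have no facets. They ask what can be said for small $N$.

Here we compute free energies and limit shapes for $N=1$, in the regime that the large $N$ limit loses: the neighborhood of a frozen phase. The frozen configuration is the \emph{brickwork}, in which every white vertex is matched to the vertex above it. We call its edges \emph{bricks}. Any other cover differs from it along disjoint upward paths, the \emph{flux lines}.

\subsection{Explicit formulas for the free energy}
Give weight $w$ to the bricks and weight $1$ to all other edges. Let $F_N(w)$ be the free energy per white vertex at multiplicity $N$, normalized so that the brickwork contributes $0$. Put $g=(2d-1)N/w-1$.

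\begin{thm}[See Theorem~\ref{thm:free}]\label{thm:intro1}
The free energy vanishes for $g\le0$. In dimension $3$, for every $N\ge1$,
\[
F_N(w)\sim\frac{25}{48\pi}\,g^2\log\frac1g\qquad\text{as }g\downarrow0 .
\]
In dimension $d\ge4$ we have $F_1(w)\sim g^2/(2u_\infty)$, where $u_\infty$ is the probability that two independent directed random walks with a common start never meet again.
\end{thm}

In the plane this \emph{Kasteleyn transition} has exponent $3/2$. Its persistence in non-integrable planar models is studied in \cite{GMRT}. Bhattacharjee, Nagle, Huse and Fisher \cite{BNHF}, working with a three-dimensional analogue of the honeycomb model, predicted that three is the upper critical dimension and that the density of flux lines there behaves like $g\log(1/g)$. The same law is predicted for spin ice in a field \cite{JCHM}. We know of no earlier proof for a three-dimensional dimer model.

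\subsection{Variational principle and limit shapes}
Take a box of height $2n$ with brickwork boundary conditions. Add $m$ vertices to the bottom face and their mirror images to the top face. Every dimer cover then contains exactly $m$ flux lines. Rescale time by $n$ and space by a suitable width $R$, and let $q_s(x)$ be the density of lines at height $s$.

\begin{thm}[Rough statement; see Theorem~\ref{thm:var}]
Let $d\ge3$. In the dilute regime, the flux lines of a uniform dimer cover concentrate exponentially fast on the unique minimizer of
\[
\iint\Big(\tfrac12|v|^2q+q^2\Big)\dd x\dd s,\qquad \partial_sq+\operatorname{div}(qv)=0,
\]
with the given boundary densities.
\end{thm}

The minimizer is explicit for parabolic boundary densities (Proposition~\ref{prop:parabola}). In three dimensions, small ends of any shape produce the same answer.

\begin{thm}[Arctic sphere; rough statement, see Theorem~\ref{thm:sphere}]\label{thm:intro3}
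Let $d=3$ and $\log^3n\ll m\ll n^2$. Put the origin at the center of the box, and measure height in units of $n$ and horizontal distance in units of
\[
2\left(\frac{mn^2}{5\log(n/\sqrt m)}\right)^{1/4}.
\]
Let $n\to\infty$, and then shrink the two ends of the bundle to the poles. The density of flux lines at $(x,s)\in\R^2\times(-1,1)$ converges to
\[
\frac2\pi\,\frac{(1-s^2-|x|^2)_+}{(1-s^2)^2},
\]
whose support is the unit ball.
\end{thm}

To our knowledge these are the first explicit limit shapes with a curved frozen boundary for the standard dimer model on $\Z^d$, $d\ge3$. They have two limitations. The density of lines tends to zero, so we do not treat regions such as the Aztec octahedron. Also, we show that a vanishing fraction of the total length of the lines lies outside the sphere, and not that every dimer there is a brick.

\subsection{Methods and related work}
Flux lines resemble the world lines of a dilute Bose gas in dimension $d-1$. Our constants are lattice analogues of the ground state energies found in \cite{Dyson,Schick,LY1,LY2}, and the functional above is a time-dependent form of the Thomas--Fermi functional \cite{LSY}. It is also a standard mean field game \cite{LL}. Its self-similar solutions and its scale invariance in two space dimensions are known in those settings \cite{CMP,PR}.

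The Bose gas proofs use the variational principle for a self-adjoint operator. We need to follow an inhomogeneous system through time from a fixed configuration, and we argue probabilistically. For the upper bound we borrow from \cite{LY1} the idea of boxes holding a large but bounded number of particles. We combine it with a last-visit decomposition as in \cite{DE}. For the lower bound we cut time into blocks and build a nearly Poisson family of disjoint paths in each block. We then join the blocks by an inequality for stable polynomials due to Anari and Oveis Gharan \cite{AO}, which extends work of Gurvits \cite{Gurvits}. Only the one-point marginals have to agree where two blocks are joined, and the loss at each junction is negligible.

\medskip
\noindent\textbf{Outline of paper.} Section~\ref{sec:background} translates dimer covers into non-colliding walks. Section~\ref{sec:bounds} proves the two bounds. We apply them to the free energy in Section~\ref{sec:free} and to the variational principle in Section~\ref{sec:var}. Section~\ref{sec:shapes} computes limit shapes, and Section~\ref{sec:questions} lists open questions.

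\section{Background and preliminaries}\label{sec:background}

\subsection{Dimer covers as walks}
Let $k=d-1\ge2$. Write points of $\Z^d$ as $(x,t)$, with \emph{column} $x\in\Z^k$ and \emph{time} $t$. The site $(x,t)$ is \emph{active} (white) if $x_1+\dots+x_k+t$ is even. The bricks are the edges $\{(x,t),(x,t+1)\}$ with $(x,t)$ active.

Given a dimer cover, let $U_t$ be the set of columns $x$ such that the edge $\{(x,t),(x,t+1)\}$ belongs to exactly one of the cover and the brickwork. We think of $U_t$ as a set of particles. Inspecting the vertices at height $t+1$ shows that dimer covers correspond to evolutions with the following rules.
\begin{itemize}
\item A particle at an active site moves to a neighboring column or stays in its column.
\item A particle at an inactive site stays in its column.
\item Two particles never occupy the same site.
\end{itemize}
Each step from an active site replaces one brick by a dimer that is not a brick.

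Fix $a\in(0,\frac1{2k})$ and put
\[
b=1-2ka,\qquad\lambda=1+b,\qquad\chi=2a/\lambda .
\]
Let $X_t$ be the random walk that, from an active site, moves to each neighboring column with probability $a$ and stays with probability $b$. From an inactive site it stays. Then $X$ is a martingale with bounded steps, and its law is invariant under translations that preserve the active sites.

Two walks \emph{meet} when they occupy the same active site. If they share any site during a time interval of positive length, then they also meet during that interval. For a family of independent walks, $\NC$ denotes the event that no two of them share a site during the time interval under consideration.

\subsection{Meeting probabilities}
Let $u_s$ be the probability that two independent walks started at the same active site do not meet during the next $s$ steps. Let $h(x,t)$ and $h'(x,t)$ be the probabilities that two independent walks visit the active site $(x,t)$. Decomposing according to the last meeting gives
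\begin{equation}\label{eq:last}
\Pb(\text{the walks meet during }[t_1,t_2])=\sum_{t=t_1}^{t_2}\sum_xh(x,t)h'(x,t)\,u_{t_2-t}.
\end{equation}

\begin{lemma}\label{lem:walk}
From any starting site, $\Pb(X_t=y)\le C(1+t)^{-k/2}$. The probability of being at an active site at time $t$ tends to $1/\lambda$ exponentially fast, and $X_t$ has covariance $(\chi t+O(1))I$. If $k\ge3$ then $u_s\to u_\infty>0$. If $k=2$ then $u_s\sim2\pi\chi\lambda^2/\log s$.
\end{lemma}

\begin{proof}
It suffices to start at $(0,0)$. The Fourier transform of $h(\cdot,t)$ satisfies $\hat h_t=B\hat h_{t-1}+b\hat h_{t-2}$, where $B=2a\sum_i\cos\theta_i$. Hence
\[
\hat h_t=\frac{z_+^{t+1}-z_-^{t+1}}{z_+-z_-},\qquad z_\pm=\tfrac12\big(B\pm\sqrt{B^2+4b}\big).
\]
At $\theta=0$ the roots are $1$ and $-b$, and nearby $z_+=1-\chi|\theta|^2/2+O(|\theta|^4)$. The point $(\pi,\dots,\pi)$ is symmetric to $0$, and elsewhere both roots have modulus less than $1$. This gives the first three claims. By Parseval's identity it also gives
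\[
G_t:=\sum_xh(x,t)^2\sim2\lambda^{-2}(4\pi\chi t)^{-k/2}.
\]
By \eqref{eq:last}, $\sum_{t\le s}G_tu_{s-t}=1$. For $k\ge3$ it follows that $u_\infty=1/\sum_tG_t$. For $k=2$, since $u_s$ is non-increasing, we get $u_s\sum_{t\le s}G_t\le1$. The identity at time $2s$ gives $1\le u_s\sum_{t\le s}G_t+\frac Cs\sum_{j\le s}u_j$, and the last term tends to $0$.
\end{proof}

For a small density $\rho$, define the coupling constant
\[
\kappa=\kappa(\rho)=\begin{cases}2\pi\chi/\log(1/\rho),&k=2,\\ u_\infty/\lambda^2,&k\ge3.\end{cases}
\]
Suppose that $\rho\to0$ and $T\to\infty$, with $\log T\sim\log(1/\rho)$ if $k=2$. Then
\begin{equation}\label{eq:kappa}
u_T\sim\lambda^2\kappa,\qquad\sum_{s\le T}u_s\sim T\lambda^2\kappa .
\end{equation}
Every block length $T$ used below satisfies these conditions.

\section{Bounds for non-colliding walks}\label{sec:bounds}

\subsection{The upper bound}
The columns are either $\Z^k$ or a sufficiently large torus of even side.

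\begin{prop}\label{prop:upper}
Fix $K\ge1$ and $\eta>0$. There is a constant $A$ such that the following holds for small $\rho$, with
\[
L=\lceil A\rho^{-1/k}\rceil,\qquad T=\lceil A\rho^{-2/k}\rceil,\qquad\eps=T\kappa\rho .
\]
Partition the columns into boxes with sides $L$ or $L+1$, and let $\varphi$ be constant on each box with values in $[0,K]$. Start finitely many independent walks at a common time in arbitrary columns $x_i$, and run them for $T$ steps. Let $Y_i$ be a function of the $i$th walk such that, uniformly as $\rho\to0$,
\begin{equation}\label{eq:Y}
\E e^{Y_i}\to1,\qquad\Pb(Y_i\le-\eps^{1/4})=o(\eps).
\end{equation}
Then
\[
\E\Big[\one_\NC\prod_ie^{Y_i}\Big]\le\exp\Big(\eps\rho\sum_x\varphi(x)^2\Big)\prod_i\Big(e^{-\eps(2\varphi(x_i)-\eta)}\,\E e^{Y_i}\Big).
\]
If $k=2$, the same bound holds with $\one_\NC$ replaced by $\prod 1/j(x,t)!$. Here the product is over the active sites at the first $T$ times, and $j(x,t)$ is the number of walks at $(x,t)$.
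\end{prop}

\begin{proof}
Note that $\eps\to0$ for fixed $A$. Let $\eta'>0$ be small, and take the starting time to be $0$. Split the walks starting in each box into groups of size $M=\lceil2K\rho L^k\rceil$ and at most one smaller group. The number $M$ stays bounded as $\rho\to0$.

Consider one group, of size $j$. Let $E_{ii'}$ be the event that walks $i$ and $i'$ meet during $J=[\eta'T,(1-\eta')T]$, and let $E$ be the union of these events. With $h_i$ the visiting probabilities, \eqref{eq:last} gives
\[
\sum_{i<i'}\Pb(E_{ii'})\ge\frac{u_T}2\sum_{t\in J}\sum_x\Big[\Big(\sum_ih_i(x,t)\Big)^2-\sum_ih_i(x,t)^2\Big].
\]
Enlarge the box by $\eta'L$ on each side. At each time it contains at most $(1+C\eta')L^k/2$ active sites. For large $A$ and $t\in J$, Chebyshev's inequality shows that each $h_i(\cdot,t)$ gives these sites mass at least $(1-\eta')/\lambda$. By Cauchy--Schwarz,
\[
\sum_x\Big(\sum_ih_i(x,t)\Big)^2\ge(1-C\eta')\frac{2j^2}{\lambda^2L^k}.
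\]
Also $\sum_xh_i(x,t)^2\le C(\eta'A)^{-k/2}\rho\le\eta'\rho$ for large $A$. By \eqref{eq:kappa},
\begin{equation}\label{eq:group}
\sum_{i<i'}\Pb(E_{ii'})\ge\eps\Big((1-C\eta')\frac{j^2}{\rho L^k}-C\eta'j\Big).
\end{equation}

Now fix $A$ and $\eta'$. During $J$, a walk visits any given site with probability $O(\rho)$. Hence $\Pb(E_{12})=O(\eps)$ by \eqref{eq:last} and \eqref{eq:kappa}. Condition on walks $1$ and $2$ up to their first meeting in $J$. Walk $3$ is independent of them, so the same estimate shows that it meets walk $1$ in the rest of $J$, including that moment, with probability $O(\eps)$. Adding the case where $1$ meets $3$ first gives $\Pb(E_{12}\cap E_{13})=O(\eps^2)$. Events for disjoint pairs are independent. By Bonferroni's inequality, $\Pb(E)=\sum\Pb(E_{ii'})+O(\eps^2)$. Using \eqref{eq:Y}, with products over the group,
\begin{equation}\label{eq:group2}
\E\Big[(1-\one_E)\prod_ie^{Y_i}\Big]\le\exp\big(-\Pb(E)+o(\eps)\big)\prod_i\E e^{Y_i}.
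\end{equation}

For a full group, $j^2/(\rho L^k)\ge2\varphi j$. For the smaller group in a box, $j^2/(\rho L^k)\ge2\varphi j-\varphi^2\rho L^k$. Different groups are independent. Multiplying \eqref{eq:group2} over the groups and taking $\eta'$ small in terms of $\eta$ and $K$ proves the first claim.

Let $k=2$. Since $j!\ge2^{\lfloor j/2\rfloor}$, the product $\prod1/j(x,t)!$ is at most the product over groups of $2^{-\mathcal M}$, where $\mathcal M$ counts the sites at which two walks of the group meet. On $E$, a pair that has met has about $\eta'T$ steps left. As $u_s\to0$, the strong Markov property shows that $\mathcal M\to\infty$ in probability, conditionally on $E$. Thus \eqref{eq:group2} also holds with $2^{-\mathcal M}$ in place of $1-\one_E$.
\end{proof}

\subsection{The lower bound}
A polynomial is \emph{stable} if it has no zeros with all variables in the open upper half plane. We use the following standard facts; see \cite{BB,Wagner}. Products of linear forms with nonnegative coefficients are stable. Each of the following operations gives a stable polynomial or zero: differentiating, identifying two variables, setting a variable equal to a real number, and discarding the monomials that are not multi-affine. A stable real polynomial $c_0+c_1z+c_2y+c_3yz$ has $c_0c_3\le c_1c_2$.

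If $p$ is multi-affine, \emph{gluing} its variables $z$ and $y$ means forming $(\partial_z+\partial_y)p|_{z=y=0}$. This preserves stability. Given an exponent $\beta_i\in[0,1]$ for each variable $\xi_i$, the \emph{capacity} of $p$ is
\[
\Cp(p)=\inf_{\xi>0}\,p(\xi)\Big/\prod_i\xi_i^{\beta_i}.
\]
Put $\mathsf h(\alpha)=\alpha^\alpha(1-\alpha)^{1-\alpha}$. The next lemma is a form of the inequality in \cite{AO}; we include its short proof.

\begin{lemma}\label{lem:glue}
Let $p$ be stable and multi-affine with nonnegative coefficients. Suppose $z$ and $y$ have exponents $\alpha$ and $1-\alpha$. If $\tilde p$ is obtained by gluing them, then $\Cp(\tilde p)\ge\mathsf h(\alpha)\Cp(p)$.
\end{lemma}

\begin{proof}
Fix positive values of the other variables and write $p=c_0+c_1z+c_2y+c_3yz$, so that $\tilde p=c_1+c_2$. If $c_3>0$, then $p\le(c_2/c_3+z)(c_1+c_3y)$. Minimizing over $z$ and $y$ separately and using the weighted AM--GM inequality,
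\[
\inf_{z,y>0}\frac p{z^\alpha y^{1-\alpha}}\le\frac{c_1^\alpha c_2^{1-\alpha}}{\mathsf h(\alpha)^2}\le\frac{c_1+c_2}{\mathsf h(\alpha)}.
\]
If $c_3=0$, letting $z=y\to\infty$ shows that the infimum is at most $c_1+c_2$.
\end{proof}

Now fix a finite set of columns and nonnegative weights $W_t(x,x')$ for the steps. The weight $W(\gamma)$ of a trajectory is the product of the weights of its steps. The \emph{block polynomial} of a time interval is
\[
p=\sum_{\mathcal F}\ \prod_{\gamma\in\mathcal F}W(\gamma)\prod_{x\text{ not a start of }\mathcal F}y_x\prod_{x\text{ an end of }\mathcal F}z_x,
\]
where $\mathcal F$ runs over families of disjoint trajectories on that interval. For a single step it is the multi-affine part of $\prod_x\big(y_x+\sum_{x'}W_t(x,x')z_{x'}\big)$. Two consecutive blocks are concatenated by multiplying their polynomials and gluing each $z_x$ of the first to the $y_x$ of the second. Hence all block polynomials are stable.

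\begin{lemma}\label{lem:block}
Let $\nu$ be a finite measure on the trajectories of a block of length at most $T$. Suppose the trajectories through any one site have mass at most $\eta/(T+1)$, where $\eta<1$. Let $\alpha(x)$ and $\alpha'(x)$ be the masses of those starting and ending at $x$, and give $y_x,z_x$ the exponents $1-\alpha(x),\alpha'(x)$. Then
\begin{equation}\label{eq:block}
\log\Cp(p)+\sum_x\log\mathsf h(\alpha(x))\ \ge\ \sum_\gamma\nu(\gamma)\log\frac{\alpha(\gamma_0)W(\gamma)}{\nu(\gamma)}-\frac{\mathcal C}{2(1-\eta)},
\end{equation}
where $\gamma_0$ is the start of $\gamma$ and $\mathcal C$ is the $\nu\otimes\nu$-mass of the pairs that share a site.
\end{lemma}

\begin{proof}
We construct a random disjoint family that contains each $\gamma$ with probability $\nu(\gamma)$. Go through the trajectories in a fixed order. Let $\pi_\gamma$ be the probability that no trajectory selected before $\gamma$ shares a site with it. On that event, select $\gamma$ with probability $\nu(\gamma)/\pi_\gamma$. Let $e_\gamma$ be the $\nu$-mass of the earlier trajectories that share a site with $\gamma$. Then $\pi_\gamma\ge1-e_\gamma$ by induction and a union bound, and $e_\gamma+\nu(\gamma)\le\eta$. So the construction is well defined.

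A coin of bias $r$ has entropy at least $r\log\frac1r+r-\frac{r^2}{2(1-r)}$. By the chain rule, the entropy of the family is at least
\[
\sum_\gamma\nu(\gamma)\Big(1-\log\nu(\gamma)-\frac{e_\gamma+\nu(\gamma)/2}{1-\eta}\Big)=\sum_\gamma\nu(\gamma)(1-\log\nu(\gamma))-\frac{\mathcal C}{2(1-\eta)}.
\]
The mean exponents of the corresponding monomial are the prescribed ones. By Jensen's inequality, $\log\Cp(p)$ is therefore at least this entropy plus $\sum\nu(\gamma)\log W(\gamma)$. Finally, $\log\mathsf h(\alpha)\ge\alpha\log\alpha-\alpha$ and $\sum_x\alpha(x)=\sum_\gamma\nu(\gamma)$.
\end{proof}

If $\nu$ is defined on a long time interval, its restrictions to consecutive blocks give matching exponents. By Lemma~\ref{lem:glue}, attaching a block to what precedes it then increases the logarithm of the capacity by at least the right side of \eqref{eq:block}.

\section{Free energy near the frozen phase}\label{sec:free}

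An \emph{$N$-dimer cover} of the torus $(\Z/n\Z)^d$, $n$ even, assigns to the edges nonnegative integers $M_e$ that sum to $N$ at every vertex. In the multinomial model its weight is proportional to $\prod_ew_e^{M_e}/M_e!$ \cite{KP,KW}. We take $w_e=w$ on bricks and $w_e=1$ elsewhere. Let $Z_n$ be the total weight divided by the weight of the $N$-fold brickwork. Let $F_N(w)$ be any limit point of $2n^{-d}\log Z_n$. Let $\vartheta_N(w)$ be any limit point of the expected number of dimers that are not bricks, per white vertex. In this section $a=b=1/(2d-1)$ and $g=(2d-1)N/w-1$.

\begin{thm}\label{thm:free}
If $g\le0$ then $F_N(w)=0$. As $g\downarrow0$,
\begin{align*}
F_N(w)&\sim\frac{25}{48\pi}g^2\log\frac1g,&\vartheta_N(w)&\sim\frac{25}{24\pi}g\log\frac1g&&(d=3,\ N\ge1),\\
F_1(w)&\sim\frac{g^2}{2u_\infty},&\vartheta_1(w)&\sim\frac g{u_\infty}&&(d\ge4).
\end{align*}
\end{thm}

\begin{proof}
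An $N$-dimer cover is a periodic evolution in which $j\le N$ particles may share a site. Suppose that $j$ particles leave an active site, with $l_1,\dots,l_{2d-1}$ of them taking the respective steps. Relative to the brickwork, this site has weight $w^{-j}N!/((N-j)!\prod_i l_i!)$. There are $j!/\prod_i l_i!$ ways to assign the steps to labeled particles. So, with respect to independent walks, the site carries the factor
\begin{equation}\label{eq:factor}
(1+g)^j\,\frac{N(N-1)\cdots(N-j+1)}{N^j\,j!}.
\end{equation}
Thus $Z_n$ is at most $(N+1)^{n^k}$ times the largest expectation of the product of these factors, over all initial configurations. If $g\le0$ the factors are at most $1$, and since $Z_n\ge1$ we get $F_N=0$.

Now let $g\downarrow0$. We show that $F_N\sim g^2/(2\lambda^2\kappa(g))$ in the stated cases. This is the claim about $F_N$, because $\lambda=6/5$ and $\chi=1/3$ when $d=3$.

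\emph{Upper bound.} Choose $\rho$ with $(2-2\eta)\kappa(\rho)\rho=g/\lambda$, so that $\kappa(\rho)\sim\kappa(g)$. Apply Proposition~\ref{prop:upper} with $\varphi\equiv1$, and with $Y_i$ equal to $\log(1+g)$ times the number of steps of walk $i$ from active sites. For $N\ge2$ use the last statement of the proposition. Here $0\le Y_i=O(\eps)$ and
\[
\log\E e^{Y_i}=(1+o(1))gT/\lambda\le(2-\eta)\eps .
\]
So each block contributes a factor of at most $\exp(\eps\rho n^k)$, whatever the number of particles. An incomplete last block contributes $e^{O(n^k)}$. Hence $F_N\le2\kappa(\rho)\rho^2$, and we let $\eta\to0$.

\emph{Lower bound.} Keep only the evolutions with at most one particle per site. By \eqref{eq:factor}, the weight of a step is its probability, multiplied by $1+g$ if it leaves an active site. Put $\vartheta=g/(\lambda^2\kappa(g))$. Let $\nu$ be the stationary measure of the walk that gives mass $\vartheta$ to each active site and $b\vartheta$ to each inactive site. Cut time into blocks with lengths between $T$ and $2T$, where $T=\lfloor1/(\vartheta\log(1/\vartheta))\rfloor$, and glue the blocks cyclically.

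In Lemma~\ref{lem:block} we may take $\eta\to0$. Per active site, the sum in \eqref{eq:block} is $\vartheta\log(1+g)$. By \eqref{eq:last} and \eqref{eq:kappa}, $\mathcal C$ is $(1+o(1))\vartheta^2\lambda^2\kappa(g)$ per active site. Therefore
\[
F_N\ge\vartheta\log(1+g)-(\tfrac12+o(1))\vartheta^2\lambda^2\kappa(g)\sim\frac{g^2}{2\lambda^2\kappa(g)}.
\]

Finally, $2n^{-d}\log Z_n$ is convex in $\log(1+g)$, and its derivative is the density in question. Bounding the derivative by the difference quotients between $g$ and $(1\pm\eta)g$ gives the formulas for $\vartheta_N$.
\end{proof}

\section{The variational principle}\label{sec:var}

\subsection{Set up and statement}
From now on $N=1$ and $a=\sqrt{k^2+1}-k$. Then $b=a^2$ and $\chi=1/\sqrt{k^2+1}$.

Call a column \emph{even} if its coordinate sum is even, and let $S$ be a set of $m$ even columns. Take a box of columns that contains every column within distance $2n$ of $S$, and the vertices of these columns at heights $1,\dots,2n$. For each even column $x\notin S$, delete $(x,1)$ and $(x,2n)$. Call the resulting graph $G(S,n)$. Its dimer covers are the evolutions with $U_0=U_{2n}=S$.

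Let $m$, $S$ and a length $R$ depend on $n$. We assume that
\begin{equation}\label{eq:regime}
\rho:=\frac m{R^k}\to0,\qquad R^{k+2}\sim\chi\kappa(\rho)\,mn^2,\qquad\mu:=\frac{R^2}{\chi n}\gg\log n .
\end{equation}
The second condition says that $\mu\sim n\kappa\rho$. It fixes $R$ by balancing the cost of bending a line against the cost of avoiding the others. Note that $m\to\infty$, so $\rho^{-1/k}=o(R)$.

We assume that the sources are \emph{regular}. This means that, for some constants $c,C>0$, they lie within distance $CR$ of the origin and are at mutual distance at least $c\rho^{-1/k}$, and that $\frac1m\sum_{x\in S}\delta_{x/R}$ converges weakly. The limit has a bounded, compactly supported density $q_0$.

For a flow $(q_s)_{0\le s\le1}$ of probability densities on $\R^k$ starting from $q_0$, define the \emph{action}
\[
\cA(q)=\inf\Big\{\int_0^1\!\!\int\Big(\tfrac12|v|^2q+q^2\Big)\dd x\dd s\ :\ \partial_sq+\operatorname{div}(qv)=0\Big\}.
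\]
There is no condition at $s=1$, which corresponds to the middle of the box.

\begin{thm}\label{thm:var}
The action has a unique minimizer $q^*$. The number $Z$ of dimer covers of $G(S,n)$ satisfies
\[
\log Z=2mn\log(1/a)-(2+o(1))\,m\mu\,\cA(q^*).
\]
For a uniform dimer cover, the measure
\[
\frac1{mn}\sum_{t=0}^{2n-1}\sum_{x\in U_t}\delta_{(t/n,\,x/R)}
\]
lies in any given weak neighborhood of $q^*_{\min(s,2-s)}(x)\dd x\dd s$ with probability at least $1-e^{-c'm\mu}$, for some $c'>0$ and all large $n$.
\end{thm}

We call $q^*$ the \emph{limit shape}. To prove the theorem, start independent walks $X^i$ at the points $x_i\in S$, run them to time $n$, and put
\[
Q_n=\frac1{mn}\sum_i\sum_{t<n}\delta_{(t/n,\,X^i_t/R)} .
\]
This is an element of the compact space $\mathcal P$ of sub-probability measures on $[0,1]\times\R^k$ with the vague topology. Set $\cA=\infty$ on the elements of $\mathcal P$ that are not flows as above.

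\begin{lemma}[Upper bound]\label{lem:ldpupper}
The action is lower semicontinuous on $\mathcal P$. For every closed set $E\subset\mathcal P$,
\[
\limsup_{n\to\infty}\frac1{m\mu}\log\Pb(\NC,\ Q_n\in E)\le-\inf_E\cA .
\]
\end{lemma}

\begin{lemma}[Lower bound]\label{lem:ldplower}
For every flow $q$, we have $\displaystyle\liminf_{n\to\infty}\frac1{m\mu}\log\Pb(\NC)\ge-\cA(q)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
The action is lower semicontinuous on a compact space, and it is finite for the constant flow. It is strictly convex where finite, because the first term is convex in $(q,qv)$ and the second is strictly convex. So $q^*$ exists and is unique. By the two lemmas, $\log\Pb(\NC)\sim-m\mu\cA(q^*)$. They also show that, conditionally on $\NC$, the probability that $Q_n$ lies outside a neighborhood of $q^*$ is at most $e^{-c'm\mu}$.

Let $\psi(U)$ be the number of evolutions from $U_0=S$ to $U_n=U$. Reflection in time gives $Z=\sum_U\psi(U)^2$. Since $b=a^2$, a single trajectory has probability $a^n$ or $a^{n+1}$. So all these evolutions have probability $a^{mn}e^{O(m)}$. There are at most $(2n+1)^{km}=e^{o(m\mu)}$ possible sets $U$, and hence
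\[
Z=e^{o(m\mu)}\big(a^{-mn}\,\Pb(\NC)\big)^2 .
\]
Let $E$ be an event for the lower half of the cover, and let $\psi(U;E)$ count the evolutions in $E$. The probability of $E$ is
\[
\frac{\sum_U\psi(U;E)\psi(U)}{\sum_U\psi(U)^2}\le\frac{\sum_U\psi(U;E)}{\max_U\psi(U)}\le e^{o(m\mu)}\,\Pb(E\mid\NC).
\]
The upper half is symmetric. Vague convergence to a measure of full mass is weak convergence, so the theorem follows.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Lemma~\ref{lem:ldpupper}]
Let $H\in C_c^\infty([0,1)\times\R^k)$, and let $\varphi\ge0$ be continuous with compact support in $[0,1]\times\R^k$. Put $V=2\varphi-\partial_sH-\frac12|\nabla H|^2$ and
\[
\Lambda_{H,\varphi}(Q)=-\int H(0,x)q_0(x)\dd x+\int V\dd Q-\iint\varphi^2\dd x\dd s .
\]
This is continuous in $Q$, and we claim that $\sup_{H,\varphi}\Lambda_{H,\varphi}=\cA$. The supremum splits into two parts. The part involving $\varphi$ equals $\iint q^2$ if $Q$ has a density $q\in L^2$, and is infinite otherwise. If the part involving $H$ is finite, the Riesz representation theorem gives $v\in L^2(Q)$ solving the continuity equation with initial value $q_0$. That part then equals the least possible value of $\frac12\int|v|^2\dd Q$. Testing the equation against cutoff functions shows that mass is conserved. This proves the claim, and with it lower semicontinuity.

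Apply Proposition~\ref{prop:upper} to the block $[t,t+T]$, with a piecewise constant approximation of $\varphi(t/n,\cdot/R)$ and with
\[
Y_i=\mu H\Big(\frac{t+T}n,\frac{X^i_{t+T}}R\Big)-\mu H\Big(\frac tn,\frac{X^i_t}R\Big)+\frac\mu n\sum_{t'=t}^{t+T-1}V\Big(\frac{t'}n,\frac{X^i_{t'}}R\Big).
\]
We have $\eps\sim\mu T/n$ and $\mu/R\sim\sqrt{\eps/(\chi T)}$. Therefore
\[
|Y_i|\le C\eps+C\sqrt{\eps/T}\,|X^i_{t+T}-X^i_t| .
\]
The Azuma--Hoeffding inequality gives \eqref{eq:Y}, and also $\E e^{Y_i}=1+\E Y_i+\frac12\E Y_i^2+o(\eps)$.

Evaluate all functions at the rescaled starting point of the walk in this block. The walk is a martingale, and the second-order Taylor term of $\mu H$ has mean $O(\mu T/R^2)=O(\eps/\mu)$. So
\[
\E Y_i=\eps(\partial_sH+V)+o(\eps),\qquad\E Y_i^2=\eps|\nabla H|^2+o(\eps),
\]
and $\log\E e^{Y_i}=2\eps\varphi+o(\eps)$. Since $L=o(R)$, the proposition gives, for any starting positions,
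\[
\E\Big[\one_\NC\prod_ie^{Y_i}\Big]\le\exp\Big(\eps m\Big(\int\varphi(t/n,x)^2\dd x+\eta+o(1)\Big)\Big).
\]
Multiply these bounds over the blocks using the Markov property. The $H$ terms telescope, and an incomplete last block contributes $o(m\mu)$ to the exponent. As $\eta$ is arbitrary,
\[
\E\big[\one_\NC\exp(m\mu\,\Lambda_{H,\varphi}(Q_n))\big]\le e^{o(m\mu)}.
\]
Given $c<\inf_E\cA$, cover the compact set $E$ by finitely many of the open sets $\{\Lambda_{H,\varphi}>c\}$ and apply Markov's inequality to each.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Lemma~\ref{lem:ldplower}]
We may assume $\cA(q)<\infty$. We first smooth the flow, then imitate it by independent walks with small drifts, and finally apply Lemma~\ref{lem:block}.

\emph{Step 1: smoothing.} By the superposition principle \cite[Theorem 8.2.1]{AGS}, there is a random path $\gamma$ such that $\gamma(s)$ has density $q_s$ and $\E\int_0^1|\dot\gamma|^2=\iint|v|^2q$ for the optimal $v$. Fix a small $\tau>0$. Let $\xi$ be an independent vector with a smooth density supported in the unit ball, and put
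\[
\Gamma(s)=\begin{cases}\gamma(0)+s\xi,&s\le\tau,\\ \gamma(0)+\tau\xi+\beta(s-\tau),&s\ge\tau,\end{cases}
\]
where $\beta=\gamma-\gamma(0)$. Let $\tilde q_s$ be the density of $\Gamma(s)$. For $s\ge\tau$ it is the convolution of $q_{s-\tau}$ with a fixed smooth kernel, which does not increase the $L^2$ norm.

The $L^2$ norm of such a convolution is continuous in the Wasserstein distance. We may therefore replace $\beta$ by a nearby random path that takes finitely many piecewise linear values, called \emph{types}. We may also assume that the conditional probabilities of the types are continuous functions of $\gamma(0)$. After these approximations,
\begin{equation}\label{eq:approx}
\frac12\E\int_0^1|\dot\Gamma|^2\dd s+\int_\tau^1\|\tilde q_s\|_2^2\dd s\le\cA(q)+\tau .
\end{equation}

\emph{Step 2: the trial measure.} Let $T_0=\lfloor\rho^{-2/k}\rfloor=o(n)$. Surround the sources by disjoint balls of radius $c\rho^{-1/k}/3$. Up to time $T_0$, condition each walk to stay in its own ball. By the invariance principle, this event has probability bounded below by a positive constant. By Lemma~\ref{lem:walk}, the expected number of walks at any site at time $T_0$ is then at most $C_0\rho$.

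Next, walk $i$ independently samples $\xi$ and a type, the latter with the probabilities assigned to the point $x_i/R$. From time $T_0$ on, it moves from an active site in direction $\pm e_l$ with probability $a(1\pm\theta_l)$, where
\[
\theta=\frac R{\chi n}\dot\Gamma(t/n),\qquad|\theta|^2=O(\mu/n)=O(\kappa\rho).
\]
Let $\nu$ be the sum of the laws of the $m$ walks. Let $I(x,t)$ be the $\nu$-mass of the trajectories through $(x,t)$.

A transition kernel that commutes with even translations increases the supremum of a measure by a factor of at most $2$. Hence $I\le2C_0\rho$ for $T_0\le t\le\tau n$, when all walks use the same kernel. At later times $I=O(\rho)$, by summing over the types. We claim that, uniformly over active sites with $t\ge\tau n$,
\begin{equation}\label{eq:local}
I(y,t)=\frac{2\rho}\lambda\big(\tilde q_{t/n}(y/R)+o(1)\big).
\end{equation}

To see this, fix a walk and condition on its type, on its position at time $T_0$, and on the times at which it changes column. These times are independent of $\xi$. Outside an event of superpolynomially small probability, they have frequency $2ka/\lambda+o(1)$ on each linear piece of $\Gamma$. Given also $\xi$, the position $X^i_t$ is a sum of independent nearest-neighbor steps. Its covariance is of order $n$, and its mean is $M_0+R'\xi$, where
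\[
M_0=x_i+R\beta(t/n-\tau)+o(R),\qquad R'\sim\tau R .
\]
The local central limit theorem applies on the relevant parity class. The point probabilities also satisfy a Gaussian upper bound: split the sum into two halves, and apply Hoeffding's inequality to one and the bound $Cn^{-k/2}$ to the other. Since $\sqrt n=o(R)$, integrating over $\xi$ gives $2R^{-k}$ times the density of $\tau\xi$ at $(y-M_0)/R$, with error $o(R^{-k})$. The parity class is the right one exactly when the walk is at an active site at time $t$, and this has probability $1/\lambda+o(1)$. Summing over the walks and types proves \eqref{eq:local}.

It follows that, with sums over active sites,
\begin{equation}\label{eq:L2}
\sum_xI(x,t)^2\le\begin{cases}2C_0\,\rho m,&T_0\le t\le\tau n,\\ 2\lambda^{-2}\rho m\,\big(\|\tilde q_{t/n}\|_2^2+o(1)\big),&t\ge\tau n.\end{cases}
\end{equation}

\emph{Step 3: gluing.} Use the transition probabilities of the original walk as weights, on a finite set of columns large enough to contain all trajectories. For the interval $[0,T_0]$ use the polynomial
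\[
p_0=\prod_i\sum_y\Pb(X^i\text{ stays in its ball and }X^i_{T_0}=y)\,z_y .
\]
It is stable, and it is multi-affine because the balls are disjoint. With the exponents $I(y,T_0)$, the AM--GM inequality gives $\log\Cp(p_0)\ge-Cm$.

Cut $[T_0,n]$ into blocks with lengths between $T$ and $2T$, where $T=\lfloor\rho^{-1}\log^{-4}(1/\rho)\rfloor$. Lemma~\ref{lem:block} applies to each of them with $\eta\to0$. Glue the blocks to $p_0$ and set the remaining variables equal to $1$. The result is at most $\Pb(\NC)$, and it is at least the capacity of the glued polynomial. So $\log\Pb(\NC)$ is at least $-Cm$ plus the sum of the right sides of \eqref{eq:block}.

The first term in \eqref{eq:block} is minus a relative entropy. By the log-sum inequality, we can bound it by treating each walk, type and value of $\xi$ separately. A tilted step from an active site has relative entropy $(1+o(1))a|\theta|^2$, and $a/\lambda=\chi/2$. So these terms add up to at least
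\[
-(1+o(1))\,m\mu\cdot\frac12\E\int_0^1|\dot\Gamma|^2\dd s .
\]

To bound $\mathcal C$, note that by Pinsker's inequality the tilted and original walks differ over one block by $O(\sqrt{T\kappa\rho})=o(u_T)$ in total variation. Hence any two tilted walks started together avoid meeting for $s\le2T$ steps with probability $(1+o(1))u_s$. The last-meeting decomposition for a block $[t_1,t_2]$ gives
\[
\mathcal C\le(1+o(1))\sum_{t=t_1}^{t_2}u_{t_2-t}\sum_xI(x,t)^2 .
\]
By \eqref{eq:kappa}, \eqref{eq:L2} and $n\kappa\rho\sim\mu$, the sum of $\mathcal C/2$ over all blocks is at most
\[
m\mu\Big(\lambda^2C_0\tau+\int_\tau^1\|\tilde q_s\|_2^2\dd s+o(1)\Big).
\]
The constant $C_0$ does not depend on $\tau$. Combine these bounds with \eqref{eq:approx} and let $\tau\to0$.
\end{proof}

\section{Computing limit shapes}\label{sec:shapes}

\subsection{Parabolic profiles}
Let $c_k=(k+2)/(2|B^k|)$, where $|B^k|$ is the volume of the unit ball. Let $r$ be a positive solution on $(0,1]$ of
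\begin{equation}\label{eq:ode}
r''=-4c_k\,r^{-k-1},\qquad r'(1)=0 .
\end{equation}
Define
\[
P_s(x)=\frac{c_k}{r(s)^k}\Big(1-\frac{|x|^2}{r(s)^2}\Big),\qquad p_s=\max(P_s,0),\qquad P_s^-=\max(-P_s,0).
\]
Then $p$ is a flow of probability densities, with velocity $xr'/r$. Write $\cA_s$ for the action on the interval $[s,1]$, and $m_2$ for the second moment of a density.

\begin{prop}\label{prop:parabola}
Let $q$ be a flow on $[s,1]$ with finite action and finite second moments, and let $v$ be its optimal velocity. Then
\begin{equation}\label{eq:excess}
\cA_s(q)-\cA_s(p)=\frac{r'(s)}{2r(s)}\big(m_2(p_s)-m_2(q_s)\big)+D_s(q),
\end{equation}
where
\[
D_s(q)=\int_s^1\!\!\int\Big(\frac12\Big|v-\frac{r'}rx\Big|^2q+(q-p)^2+2P^-q\Big)\ge0 .
\]
In particular, if $r(0)>0$ and $q_0=p_0$, the limit shape is $p$, and its support is bounded by the surface $|x|=r(s)$.
\end{prop}

\begin{proof}
Let $H(s,x)=\frac{r'(s)}{2r(s)}|x|^2-2c_k\int_s^1r^{-k}$. Then $H(1,\cdot)=0$, and \eqref{eq:ode} gives $\partial_sH+\frac12|\nabla H|^2=2P$. By the continuity equation,
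\[
\frac{\mathrm d}{\mathrm ds}\int Hq=\int\Big(2P+\frac12|v|^2-\frac12|v-\nabla H|^2\Big)q .
\]
Integrate over $[s,1]$ and use $q^2-2Pq=(q-p)^2-p^2+2P^-q$. This yields
\[
\cA_s(q)=-\int H(s,x)q_s(x)\dd x-\int_s^1\!\!\int p^2+D_s(q).
\]
Subtract the same identity for $p$, for which $D_s(p)=0$.
\end{proof}

For $d=3$ we have $c_2=2/\pi$, and the solutions of \eqref{eq:ode} are
\[
r(s)^2=r_1^2-\frac8{\pi r_1^2}(1-s)^2 .
\]
The boundary of the limit shape is therefore part of an ellipsoid.

\subsection{The arctic sphere}
Let $d=3$, so that $\chi^2=1/5$. If $\log^3n\ll m\ll n^2$, the assumptions \eqref{eq:regime} hold with
\[
R^4=\frac{2\pi}5\,\frac{mn^2}{\log(n/\sqrt m)} .
\]
Indeed, $\log(1/\rho)\sim\log(n/\sqrt m)$, and $\mu$ is of order $\sqrt{m/\log(n/\sqrt m)}$. From now on $p$ denotes the parabolic flow that starts from a point, for which
\[
r(s)^2=\sqrt{8/\pi}\;s(2-s).
\]

\begin{thm}\label{thm:sphere}
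Fix $C_1>0$. For each $\delta>0$, let $q^\delta$ be the limit shape for an initial density supported in the disc of radius $\delta$ and bounded by $C_1\delta^{-2}$. As $\delta\to0$, $q^\delta$ converges to $p$ in $L^2([s,1]\times\R^2)$ for every $s>0$, and hence weakly on $[0,1]\times\R^2$.
\end{thm}

The equatorial radius in lattice units is $(8/\pi)^{1/4}R$. Its fourth power is $16mn^2/(5\log(n/\sqrt m))$, so Theorems~\ref{thm:var} and~\ref{thm:sphere} give Theorem~\ref{thm:intro3}.

\begin{proof}
The function $f\mapsto\|f\|_2^2$ is convex along geodesics of the Wasserstein distance $W_2$ \cite{McCann}. Hence two densities $f,f'$ can be joined in time $t$ with action at most
\begin{equation}\label{eq:join}
\frac{W_2(f,f')^2}{2t}+t\max\big(\|f\|_2^2,\|f'\|_2^2\big).
\end{equation}
Write $q=q^\delta$ and $s_0=\delta^2$. Constants below depend only on $C_1$.

We first show that $D_{s_0}(q)$ is bounded. By \eqref{eq:join}, we can join $q_0$ to $p_{s_0}$ in time $s_0$ with action at most $C$, and then follow $p$. Let $\mathcal K=\frac12\int_0^{s_0}\!\int|v|^2q$. Since $q$ is a minimizer,
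\[
\mathcal K+\cA_{s_0}(q)\le C+\cA_{s_0}(p).
\]
We have $0\le r'/(2r)\le1/(4s)$ and $\sqrt{m_2(q_{s_0})}\le\delta+\sqrt{2s_0\mathcal K}$. So
\[
\frac{r'(s_0)}{2r(s_0)}\,m_2(q_{s_0})\le\frac{(1+\sqrt{2\mathcal K})^2}4\le\frac12+\mathcal K .
\]
Now \eqref{eq:excess} gives $D_{s_0}(q)\le C+\frac12$.

Since $\int_{\delta^2}^\delta\dd s/s=\log(1/\delta)$, there is a time $s\in[\delta^2,\delta]$ at which
\[
s\int\big((q_s-p_s)^2+2P_s^-q_s\big)\dd x\le\frac{C}{\log(1/\delta)} .
\]
Rescale space by $r(s)$, which is of order $\sqrt s$. The rescaled density $f$ of $q_s$ converges in $L^2$ to $\frac2\pi(1-|x|^2)_+$ as $\delta\to0$, and $\int(|x|^2-1)_+f\to0$. So it converges weakly and its second moments are uniformly integrable. Undoing the scaling,
\[
W_2(q_s,p_s)=o(\sqrt s),\qquad m_2(q_s)-m_2(p_s)=o(s),\qquad\|q_s\|_2^2\le C/s .
\]

Fix a small $\tau>0$. The restriction of $q$ to $[s,1]$ minimizes $\cA_s$ among flows starting from $q_s$. Compare it with the flow that joins $q_s$ to $p_{(1+\tau)s}$ in time $\tau s$ and then follows $p$. Since $W_2(p_s,p_{(1+\tau)s})\le C\tau\sqrt s$, the bound \eqref{eq:join} gives
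\[
\cA_s(q)\le\cA_s(p)+C\tau+o(1).
\]
The second-moment term in \eqref{eq:excess} is $o(1)$ at this time $s$. Letting $\delta\to0$ and then $\tau\to0$, we conclude that $D_s(q)\to0$. As $s\le\delta$, this proves the theorem.
\end{proof}

\section{Open questions}\label{sec:questions}

\begin{question}
With probability tending to one, is every dimer outside a slightly enlarged arctic sphere a brick? How does the outermost flux line fluctuate?
\end{question}

\begin{question}
In Theorem~\ref{thm:sphere} the sources shrink after $n\to\infty$. Does the same sphere appear when they are packed into a disc of radius $O(\sqrt m)$?
\end{question}

\begin{question}
What is the next term in Theorem~\ref{thm:free}? In dimension three we expect a term of order $g^2$ whose coefficient depends on $N$.
\end{question}

\begin{question}
What is the shape of the bundle when $m$ is of order $n^2$? In particular, how does its boundary depart from an ellipsoid as $m/n^2$ increases from zero?
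\end{question}

\end{document}
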